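\documentclass[11pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{{\bf
{\large A RIGIDITY ESTIMATE FOR YANG--MILLS INSTANTONS}\\
{\large OF EVERY CHARGE VIA A GRADIENT FLOW}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the squared $W^{1,2}$ distance from a connection of charge $k$ over $S^4$ to the instantons by $C(1+k)$ times its excess energy, as long as the excess stays a fixed amount below the energy of an instanton--anti-instanton pair. Both the growth in $k$ and the energy threshold are optimal. In a weaker scale-invariant norm, the constant is independent of the charge.
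\end{abstract}

\section{Introduction}

Let $E$ be an $SU(n)$ vector bundle, $n\geq 2$, over the unit sphere $S^4\subset\R^5$, oriented so that the charge $k=c_2(E)$ is nonnegative. We use the norm $|X|^2=-\tr X^2$ on $\mathfrak{su}(n)$, and $|F|^2=\sum_{i<j}|F_{ij}|^2$ on two-forms. By Chern--Weil theory, the Yang--Mills energy of a $W^{1,2}$ connection $A$ on $E$ exceeds $8\pi^2k$ by
$$e(A):=\int|F_A|^2-8\pi^2k=2\int|F_A^+|^2 .$$
The $W^{1,2}$ connections with $e(A)=0$ are the \emph{instantons}. They exist for every $k$, and are smooth in suitable local gauges \cite{AHS,DK}. The rigidity problem is to determine how well $e(A)$ controls the distance from $A$ to an instanton. For one-forms with values in $\ad E$ we write
$$\|a\|_A^2:=\int|\nabla_Aa|^2+|a|^2 .$$
Throughout, $\|\cdot\|_p$ is the $L^p$ norm and $|x-y|$ is the distance in $\R^5$.

\begin{thm}\label{main}
For each $D\in(0,16\pi^2)$ there is a constant $C_D$, independent of $k$ and $n$, with the following property. If $A$ is a $W^{1,2}$ connection on $E$ with $e(A)<D$, then some instanton $B$ on $E$ satisfies
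\begin{align}
\|A-B\|_B^2&\leq C_D\,(1+k)\,e(A),\label{H1}\\
\|A-B\|_{4}^2&\leq C_D\,(1+k)^{1/2}\,e(A),\label{L4}\\
\sup_{y\in S^4}\int\frac{|A-B|^2(x)}{|x-y|^2}\,dx&\leq C_D\,e(A).\label{Kato}
\end{align}
\end{thm}

At the level of curvature, no hypothesis on the energy is needed.

\begin{cor}\label{curv}
With $C$ universal, every $W^{1,2}$ connection $A$ on $E$ admits an instanton $B$ on $E$ with
$$\int|F_A-F_B|^2\leq C(1+k)\,e(A).$$
\end{cor}

The powers of $1+k$ in Theorem \ref{main} cannot be lowered, and $16\pi^2$ cannot be raised.

\begin{thm}\label{sharp}
\emph{(i)} There are universal constants $c>0$ and $k_0$ such that if $k\geq k_0$, then $E$ carries smooth connections $A$, with $e(A)>0$ arbitrarily small, for which every instanton $B$ satisfies
$$\|A-B\|_B^2\geq c(1+k)e(A)\quad\text{and}\quad\|A-B\|_4^2\geq c(1+k)^{1/2}e(A).$$
\emph{(ii)} For every $k\geq0$ there are smooth connections $A_j$ on $E$ with $e(A_j)\to16\pi^2$ whose $L^4$ distance from the set of instantons tends to infinity. In particular \eqref{H1} and \eqref{L4} fail for every $D>16\pi^2$.
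\end{thm}

The model for these results is the estimate of Bernand-Mantel, Muratov and Simon \cite{BMS} for degree one maps $S^2\to S^2$. Topping \cite{Topping} derived it by running a gradient flow and bounding the length of the trajectory with a \L ojasiewicz inequality that remains valid in the presence of bubbling. That is the idea we use here. For maps of higher degree the linear estimate is false \cite{DSW}, and Rupflin's sharp replacement \cite{Rupflin} involves a logarithm and a collection of rational maps; see also \cite{RW}. For connections, by Theorem \ref{main}, a single instanton suffices and there is no logarithm.

The closest earlier work in gauge theory is that of Taubes. He perturbed almost anti-self-dual connections to instantons \cite{T82,T89}, under hypotheses on $F_A^+$ that do not follow from smallness of $e(A)$; norms like the one in \eqref{Kato} come from \cite{T89}. In \cite{T84} he worked in the $W^{1,2}$ geometry of a fixed bundle to retract a small energy neighbourhood of the instantons onto them. For a fixed bundle and sufficiently small excess, with unspecified constants, \eqref{H1} is close to that work and to the gluing theory in \cite[Chapter 7]{DK}, and we do not regard that case as our contribution. What is new, to our knowledge, is the optimal dependence on the charge, including the charge-independent bound \eqref{Kato}, over the optimal range of energies.

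The number $16\pi^2$ is familiar from gap theorems. Gursky, Kelleher and Streets \cite{GKS} showed that critical points with $e(A)<16\pi^2$ are instantons. Dayaprema and Waldron \cite{DW}, following \cite{Waldron}, showed that the Yang--Mills flow retracts this whole sublevel set onto the instantons. For $SU(2)$, Waldron and Yin \cite{WY} have pushed the gap for critical points slightly beyond $16\pi^2$. Theorem \ref{sharp}(ii) shows that rigidity does not extend with it.

\section{A \L ojasiewicz inequality for the Yang--Mills energy}

Constants $C$ are universal, and constants $C_D$ depend only on $D$. All measures in this section and the next are finite, nonnegative and absolutely continuous. We write $|\nu|$ for the mass of such a measure, and
$$h_\nu(x):=\int|x-y|^{-2}\,d\nu(y).$$
When $\om=F_A^+$, the following key lemma bounds the excess energy by the gradient of the energy, measured in any one of a large family of metrics.

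\begin{lemma}\label{key}
Let $A$ be a $W^{1,2}$ connection on $E$ with $e(A)<D<16\pi^2$. Let $w\in L^2(S^4)$ be nonnegative and let $\nu$ be a measure. Then every self-dual $\ad E$-valued two-form $\om\in L^2$ satisfies
$$\|\om\|_2\leq C_D\big(1+k+\|w\|_2^2+|\nu|\big)^{1/2}J,$$
where
$$J:=\sup\Big\{\int\langle\om,d_A^+a\rangle\ :\ \|a\|_A^2+\int(w+h_\nu)|a|^2\leq1\Big\}.$$
\end{lemma}

We prove this with the Bochner formula in a conformal metric that opens up the regions where energy concentrates. Metrics adapted to concentration are used for maps in \cite{Rupflin}. Changing the metric conformally in a Bochner formula goes back to Hijazi \cite{Hijazi}, and absorbing $|F^+|$ into the scalar curvature is the device of \cite{GKS}.

Let $L=-\Delta+2$ be the conformal Laplacian, whose Green's function is $(4\pi^2|x-y|^2)^{-1}$, and put $\cE(v)=\int|\nabla v|^2+2v^2$. The sharp Sobolev inequality \cite{Aubin} reads
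\begin{equation}\label{sob}
S\|v\|_4^2\leq\cE(v),\qquad S=2(8\pi^2/3)^{1/2}.
\end{equation}
With Kato's inequality $|\nabla|a||\leq|\nabla_Aa|$ it gives $\|a\|_4\leq C\|a\|_A$ for every $A$. Also, if $u>0$, then testing $Lu$ against $v^2/u$ gives
\begin{equation}\label{ground}
\int\frac{Lu}{u}\,v^2\leq\cE(v).
\end{equation}

By a \emph{weight of order $N\geq1$} we mean a function
$$m=(q_1+\dots+q_N)^{1/2},\qquad q_i(x)=\frac1{|x-x_i|^2+r_i^2},$$
with $x_i\in S^4$ and $r_i\in(0,2]$, repetitions being allowed. Every such weight satisfies
\begin{equation}\label{wt}
m^2\geq\tfrac18,\qquad|\nabla m|\leq m^2,\qquad Lm>0,\qquad\int m^2v^2\leq N\cE(v).
\end{equation}
The first assertion is clear. The second follows from $|\nabla q_i|\leq2q_i^{3/2}$; it holds on all of $\R^5$, so $1/m$ is $1$-Lipschitz. For the other two, write $q_i=1/(2(t-s))$ with $t=1+r_i^2/2$ and $s=x\cdot x_i$. Since $\Delta s=-4s$ and $|\nabla s|^2=1-s^2$,
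$$\frac{Lq_i}{q_i}=\frac{2(t^2-1)}{(t-s)^2}>0,\qquad|\nabla\log q_i|^2=\frac{1-s^2}{(t-s)^2}.$$
The identity
$$\frac{L\sqrt h}{\sqrt h}=\frac{Lh}{2h}+\frac14|\nabla\log h|^2+1$$
with $h=m^2$ gives $Lm>0$. With $h=q_i$ it gives $L\sqrt{q_i}/\sqrt{q_i}\geq\frac14\big(\frac{t+s}{t-s}+1\big)\geq q_i$. Hence $\int q_iv^2\leq\cE(v)$ by \eqref{ground}, and we sum over $i$. Letting $r_i\to0$ also yields Hardy's inequality
\begin{equation}\label{hardy}
\int|x-y|^{-2}v(x)^2\,dx\leq\cE(v).
\end{equation}

The order of the weight will be the source of the factor $1+k$. We control it by a selection argument in the style of Cartan's lemma.

\begin{lemma}\label{select}
Given a measure $\mu$ and $\ep\in(0,1]$, there is a weight $m$ of order at most $1+|\mu|/\ep$ such that for all $v\in W^{1,2}(S^4)$,
\begin{equation}\label{sel1}
\int h_\mu v^2\leq C\ep\int|\nabla v|^2+m^2v^2 .
\end{equation}
Moreover, if $f\geq0$ and $f^2dx\leq\mu$, then
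\begin{equation}\label{sel2}
\int fv^2\leq C\sqrt\ep\int|\nabla v|^2+m^2v^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $B(x,r)=\{y\in S^4:|x-y|\leq r\}$. Choose a ball $B(x_1,r_1)$ of least radius among those of measure at least $\ep$. By absolute continuity, $r_1>0$ and the measure is exactly $\ep$. Restrict $\mu$ to the complement of this ball and repeat, until less than $\ep$ of mass remains. This takes at most $|\mu|/\ep$ steps, and the radii do not decrease. Add one more ball, of radius $2$, and let $m$ be the weight with these centres and radii.

For any $x$ and $r$, once the balls with $r_i\leq r$ have been removed, the mass left in $B(x,r)$ is less than $\ep$. Those removed balls that meet $B(x,r)$ have $|x-x_i|\leq2r$. Therefore
$$\mu(B(x,r))\leq\ep\big(1+n(x,r)\big),\qquad n(x,r):=\#\{i:|x-x_i|^2+r_i^2\leq5r^2\}.$$
Note that $n(x,r)\leq5r^2m(x)^2$ and $\int_0^\infty2r^{-3}n(x,r)\,dr=5m(x)^2$.

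Set $\varrho=1/(10m)$, which is $\frac1{10}$-Lipschitz. The part of $h_\mu(x)$ coming from $|x-y|>\varrho(x)$ is at most
$$\int_{\varrho(x)}^\infty2r^{-3}\mu(B(x,r))\,dr\leq105\,\ep\,m(x)^2 .$$
If instead $|x-y|\leq\varrho(x)$, then $x\in B(y,2\varrho(y))$. Applying \eqref{hardy} to a cut-off of $v$ gives
$$\int_{B(y,2\varrho(y))}\frac{v^2}{|x-y|^2}\,dx\leq C\int_{B(y,3\varrho(y))}|\nabla v|^2+m^2v^2 .$$
Integrate this against $d\mu(y)$. For fixed $x$, the points $y$ with $x\in B(y,3\varrho(y))$ lie in $B(x,5\varrho(x))$, which has measure at most $3\ep$. This proves \eqref{sel1}.

For \eqref{sel2} we may assume by monotone convergence that $f$ is bounded and not identically zero. Then $h=L^{-1}(f^2)$ satisfies $0<h\leq h_\mu$, and \eqref{ground} gives
$$\int fv^2\leq\Big(\int\frac{f^2}hv^2\Big)^{1/2}\Big(\int hv^2\Big)^{1/2}\leq\cE(v)^{1/2}\Big(\int h_\mu v^2\Big)^{1/2}.$$
We conclude using \eqref{sel1} and $m^2\geq\frac18$.
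\end{proof}

Now let $A$ be smooth and let $\psi$ be a smooth self-dual $\ad E$-valued form. For a conformally flat metric of scalar curvature $R$, the Bochner formula \cite{BL} is
$$2\int|d_A\psi|^2=\int|\nabla_A\psi|^2+\frac R3|\psi|^2+2\sqrt2\sum_{\rm cyclic}\langle F_1^+,[\psi_2,\psi_3]\rangle,$$
with components taken in a suitably oriented orthonormal basis of $\Lambda^+$. We have $|[X,Y]|\leq\sqrt2|X||Y|$ for every $n$, as one sees by diagonalising $X$. The last term is thus at most
$$4\sum_{\rm cyclic}|F_1^+||\psi_2||\psi_3|\leq\tfrac4{\sqrt3}|F_A^+||\psi|^2$$
in absolute value. We use this in the metric $u^2g_{S^4}$, where $u>0$ is smooth and $R=6u^{-3}Lu$. Apply Kato's inequality, and combine the gradient term with one half of the scalar curvature term using the conformal invariance of $\cE$. Since $|d_A\psi|=|d_A^*\psi|$, the result, written in the round metric, is
\begin{equation}\label{boch}
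2\int\frac{|d_A^*\psi|^2}{u^2}\geq\cE\Big(\frac{|\psi|}u\Big)+\int\Big(\frac{Lu}u-\frac4{\sqrt3}|F_A^+|\Big)\frac{|\psi|^2}{u^2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{key}]
Because $\|a\|_4\leq C\|a\|_A$, the quantity $J$ is continuous in $(A,\om)\in W^{1,2}\times L^2$. We may therefore take $A$ and $\om$ smooth. Put $\theta=(D/16\pi^2)^{1/2}<1$. The hypothesis says precisely that $\frac2{\sqrt3}\|F_A^+\|_2<\theta S$, so we can pick a smooth $V\geq\frac2{\sqrt3}|F_A^+|$ with $\|V\|_2\leq\theta S$. By \eqref{sob},
\begin{equation}\label{coer}
\int Vv^2\leq\theta\,\cE(v).
\end{equation}

We first choose the weight. Lemma \ref{select}, applied to $V^2dx$ with a small universal parameter, gives a weight $m_0$ of order $N_0\leq C$ with
\begin{equation}\label{m0}
2\int Vv^2\leq\frac12\int|\nabla v|^2+m_0^2v^2 .
\end{equation}
Apply the lemma again, to $\mu=(|F_A|^2+w^2)dx+\nu$, with a small $\ep$ to be fixed in terms of $D$. This gives a weight $m_1$ of order
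\begin{equation}\label{N1}
N_1\leq C\ep^{-1}\big(1+k+\|w\|_2^2+|\nu|\big).
\end{equation}
Define $m^2=m_1^2+N_1m_0^2$. Then $m$ is a weight of order $N=N_1(1+N_0)\leq CN_1$, and \eqref{sel1} and \eqref{sel2} hold for this $\mu$ and $m$. Until $\ep$ is fixed, no constant will depend on it.

We claim that every smooth self-dual $\psi$ satisfies
\begin{equation}\label{claim}
N_1^{-1}\|\psi\|_2^2+\cE(|\psi|/m)\leq C_DP^2,\qquad P:=\|m^{-1}d_A^*\psi\|_2 .
\end{equation}
By \eqref{coer} there is a smooth solution $z$ of $(L-V)z=Vm$, and testing with its negative part shows that $z\geq0$. Testing with $z$ and using \eqref{wt} gives
$$(1-\theta)\cE(z)\leq\|V\|_2\|mz\|_2\leq S\big(N\cE(z)\big)^{1/2},$$
so $\|z\|_4^2\leq C_DN$. The function $u=m+z\geq m$ has $(L-V)u=Lm>0$. With $f=|\psi|/u$, it follows from \eqref{boch} and \eqref{coer} that
$$2P^2\geq\cE(f)-\int Vf^2\geq(1-\theta)\cE(f).$$
Consequently
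$$\|\psi\|_2\leq\|mf\|_2+\|z\|_4\|f\|_4\leq C_D\big(N\cE(f)\big)^{1/2}\leq C_DN_1^{1/2}P .$$
Next use \eqref{boch} with $u=m$. Since $Lm>0$ and $m_0^2\leq m^2/N_1$, inequality \eqref{m0} gives
$$2P^2\geq\tfrac12\cE(|\psi|/m)-\tfrac12N_1^{-1}\|\psi\|_2^2 .$$
These two estimates prove \eqref{claim}.

To apply the claim we must first regularise $\om$. Consider the quadratic form
$$Q(a):=\|d_A^*a\|_2^2+2\|d_A^+a\|_2^2+\|ma\|_2^2 .$$
The Bochner formula for one-forms, together with the bound $\big|\|d_A^+a\|_2^2-\|d_A^-a\|_2^2\big|\leq C\int|F_A||a|^2$ from Stokes' theorem, gives
$$\|\nabla_Aa\|_2^2\leq\|d_A^*a\|_2^2+2\|d_A^+a\|_2^2+C\int|F_A||a|^2 .$$
For small $\ep$, \eqref{sel2} with $v=|a|$ bounds the last term by $\frac12(\|\nabla_Aa\|_2^2+\|ma\|_2^2)$. Using \eqref{sel1} and \eqref{sel2} for $h_\nu$ and $w$ as well, we obtain
\begin{equation}\label{Q}
\|a\|_A^2+\int(w+h_\nu)|a|^2\leq CQ(a).
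\end{equation}
Let $\beta$ be the smooth solution of the coercive elliptic equation
$$d_Ad_A^*\beta+2d_A^*d_A^+\beta+m^2\beta=d_A^*\om .$$
By \eqref{Q} we have $Q(\beta)=\int\langle\om,d_A^+\beta\rangle\leq CJQ(\beta)^{1/2}$. Setting $\xi=d_A^*\beta$ and $\psi=\om-2d_A^+\beta$, we therefore have
\begin{equation}\label{split}
d_A^*\psi=d_A\xi+m^2\beta,\qquad\|\xi\|_2+\|\om-\psi\|_2+\|m\beta\|_2\leq CJ .
\end{equation}

It remains to bound $P$ for this $\psi$. Pair the equation in \eqref{split} with $m^{-2}d_A^*\psi$, and write $m^{-2}d_A\xi=d_A(m^{-2}\xi)+2m^{-3}dm\otimes\xi$. Since $d_Ad_A=[F_A,\cdot\,]$ and $|\nabla m|\leq m^2$, we find
$$P^2\leq\sqrt2\int|F_A^+|\,\frac{|\psi|}m\,\frac{|\xi|}m+CPJ .$$
By \eqref{coer} and \eqref{claim}, $\int|F_A^+||\psi|^2m^{-2}\leq C_DP^2$. By \eqref{sel2} and \eqref{split},
$$\int|F_A^+|\frac{|\xi|^2}{m^2}\leq C\sqrt\ep\big(\|m^{-1}d_A\xi\|_2^2+\|\xi\|_2^2\big)\leq C\sqrt\ep\,(P+J)^2 .$$
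Thus $P^2\leq C_D\ep^{1/4}P(P+J)+CPJ$. We now fix $\ep$, depending only on $D$, so small that this implies $P\leq CJ$. Then \eqref{claim} and \eqref{split} give $\|\om\|_2\leq C_DN_1^{1/2}J$, and \eqref{N1} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}
Put $\delta_0=\|F_A^+\|_2$, so that $e(A)=2\delta_0^2$. There is nothing to prove unless $\delta_0>0$. Let $H$ be the space of $W^{1,2}$ one-forms with values in $\ad E$, with the norm $\|\cdot\|_A$. This is equivalent to the usual norm, because $\|a\|_4\leq C\|a\|_A$, and so $H$ is a Hilbert space.

We will run the gradient flow of the energy of $A+b$, for $b\in H$. The metric is chosen so that the length of a path controls all three of the quantities in the theorem. Fix an integer $p\geq2$ and define
$$K_b(y)=\int\frac{|b(x)|^2}{|x-y|^2}\,dx,\qquad\Phi(b)=\Big(\int(\delta_0^2+K_b)^p\,d\sigma\Big)^{1/p},$$
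where $\sigma$ is the volume measure normalised to have mass one. Set
$$w_b=\frac{|b|^2}{\delta_0^2},\qquad\nu_b=(1+k)\Big(\frac{\delta_0^2+K_b}{\Phi(b)}\Big)^{p-1}\sigma .$$
By H\"older's inequality, $|\nu_b|\leq1+k$. Our metric at the point $b$ is
$$G_b(a)=\|a\|_A^2+\int(w_b+h_{\nu_b})|a|^2=\|a\|_A^2+\int w_b|a|^2+\int K_a\,d\nu_b .$$
By \eqref{hardy}, $b\mapsto K_b$ is a bounded quadratic map from $H$ to $L^\infty$. Hence $G$ is a smooth Riemannian metric on $H$, and it dominates $\|\cdot\|_A^2$. The function $b\mapsto\frac12\|F_{A+b}^+\|_2^2$ is a continuous polynomial on $H$. Its downward gradient flow is thus an ordinary differential equation with a smooth right-hand side.

Let $b(t)$, $t\in[0,T)$, be the maximal solution with $b(0)=0$, and write
$$\delta=\|F_{A+b}^+\|_2,\qquad s=G_b(\dot b)^{1/2},\qquad Y=\big(1+k+\|w_b\|_2^2\big)^{1/2}.$$
Then $\delta\dot\delta=-s^2$, so $e(A+b)<D$ throughout. Also $\delta>0$, since its zeros are stationary points of the flow.

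Because $|b|^2\leq8\pi^2w_b$, replacing $\|a\|_A$ by $\|a\|_{A+b}$ changes $G_b(a)$ by at most a universal factor. Lemma \ref{key}, applied to $A+b$ with $\om=F_{A+b}^+$, $w=w_b$ and $\nu=\nu_b$, therefore gives $\delta\leq C_DYs$. It follows that
\begin{equation}\label{speed}
s\leq-C_DY\dot\delta\qquad\text{and}\qquad\dot\delta\leq-(C_DY)^{-2}\delta .
\end{equation}
On the other hand,
$$\dot Y=\frac1Y\int w_b\,\frac{2\langle b,\dot b\rangle}{\delta_0^2}\leq\frac2{\delta_0Y}\int w_b^{3/2}|\dot b|\leq\frac{2s}{\delta_0}.$$
Thus $\frac d{dt}\log Y\leq-C_D\dot\delta/\delta_0$. Integrating this, and then \eqref{speed}, we obtain
\begin{equation}\label{length}
Y\leq C_D(1+k)^{1/2},\qquad\int_0^Ts\,dt\leq C_D(1+k)^{1/2}\delta_0 .
\end{equation}
In particular $b(t)$ converges in $H$ as $t\uparrow T$, which forces $T=\infty$. Call the limit $b_p$. By \eqref{speed}, $\delta$ decays exponentially, so $A+b_p$ is an instanton.

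Along the flow we also have
\begin{align*}
\frac{d}{dt}\Phi(b)=\frac1{1+k}\int\partial_tK_b\,d\nu_b
&\leq\frac2{1+k}\Big(\int K_b\,d\nu_b\Big)^{1/2}\Big(\int K_{\dot b}\,d\nu_b\Big)^{1/2}\\
&\leq2(1+k)^{-1/2}\Phi(b)^{1/2}s,
\end{align*}
and $\Phi(0)=\delta_0^2$. Together with \eqref{length}, this shows that
\begin{equation}\label{three}
\begin{gathered}
\|b_p\|_A^2\leq C_D(1+k)\delta_0^2,\qquad\|b_p\|_4^2\leq C_D(1+k)^{1/2}\delta_0^2,\\
\|K_{b_p}\|_{L^p(\sigma)}\leq C_D\delta_0^2,
\end{gathered}
\end{equation}
with constants independent of $p$.

Now let $p\to\infty$. A subsequence of $b_p$ converges to some $b$, weakly in $H$ and strongly in $L^2$. The equation $F_A^++d_A^+b_p+(b_p\wedge b_p)^+=0$ passes to the limit, so $B=A+b$ is an instanton. The first two bounds in \eqref{three} hold for $b$ by lower semicontinuity. They give \eqref{L4}, and also \eqref{H1}, because $\|b\|_B\leq\|b\|_A+C\|b\|_4^2$ and $\delta_0^2<8\pi^2$.

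Finally, $K_{b_p}\to K_b$ in $L^1$, so $\|K_b\|_{L^q(\sigma)}\leq C_D\delta_0^2$ for every finite $q$. Hence $K_b\leq C_D\delta_0^2$ almost everywhere. Since $K_b$ is lower semicontinuous, by Fatou's lemma, this holds everywhere, which is \eqref{Kato}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curv}]
If $e(A)<8\pi^2$, apply Theorem \ref{main} with $D=8\pi^2$, and use
$$\|F_A-F_B\|_2\leq C\|A-B\|_B+C\|A-B\|_4^2 .$$
Otherwise any instanton $B$ will do, since then
$$\|F_A-F_B\|_2^2\leq2e(A)+32\pi^2k\leq(2+4k)e(A).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{sharp}}

We need the instantons of Jackiw, Nohl and Rebbi \cite{JNR}, in the geometric form given in \cite{AHS}. For distinct $x_0,\dots,x_k\in S^4$, let
$$\phi=\rho^2\sum_{i=0}^k|x-x_i|^{-2},\qquad\rho=(1+k)^{-1/2}.$$
Away from these points $L\phi=0$, so $\phi^2g_{S^4}$ is scalar-flat and conformally flat. Its Levi-Civita connection on $\Lambda^+$ is therefore anti-self-dual. It extends over the points $x_i$ as the adjoint connection of a smooth $SU(2)$ instanton $B_0$ of charge $k$. Adding a trivial summand, we regard $B_0$ as an instanton on $E$.

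On $\R^4$, the same construction with $\phi(y)=\gamma+|y|^{-2}$, where $\gamma>0$, gives the standard instanton of charge one. Its curvature components span $\mathfrak{su}(2)$ at every point.

\begin{proof}[Proof of \emph{(i)}]
Choose the $x_i$ at mutual distance at least $C^{-1}k^{-1/4}$. Then a ball of radius $r\geq C^{-1}k^{-1/4}$ contains at most $Ckr^4$ of them, so
$$\gamma_i:=\rho^2\sum_{j\neq i}|x_i-x_j|^{-2}\in[\tfrac18,C].$$
For large $k$ the annuli $U_i=\{\rho<|x-x_i|<2\rho\}$ are disjoint. In normal coordinates at $x_i$, dilated by $\rho^{-1}$, we have $\phi=\gamma_i+|y|^{-2}+O(k^{-1/4})$ on $U_i$, and likewise for derivatives.

We claim that for $k\geq k_0$, and all one-forms $a$ with values in the $\mathfrak{su}(2)$ summand of $\ad E$,
\begin{equation}\label{poinc}
\int_{U_i}|a|^2\leq C\rho^2\int_{U_i}|\nabla_{B_0}a|^2 .
\end{equation}
If not, take a sequence of counterexamples with $k\to\infty$, dilate, and normalise in $L^2$. The connection coefficients depend only on $d\log\phi$ and the round metric, so along a subsequence they converge to those of a standard instanton. Rellich's theorem then produces a nonzero parallel $\mathfrak{su}(2)$-valued one-form on a flat annulus. Its components commute with the curvature of the standard instanton, which is impossible.

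Away from the $x_i$, the identity map of $\Lambda^+$ defines a self-dual form $\Sigma$ with values in the $\mathfrak{su}(2)$ summand. It is parallel for $\phi^2g_{S^4}$, so $d_{B_0}\Sigma=0$, and we can normalise it so that $|\Sigma|=\phi^2$ in the round metric. Let $\om=\chi\Sigma$, where the smooth cut-off $\chi$ vanishes on each $B(x_i,\rho)$, equals one outside the balls $B(x_i,2\rho)$, and has $|\nabla\chi|\leq C/\rho$. Since $\phi\geq\frac14$, we have $\|\om\|_2\geq C^{-1}$. The form $d_{B_0}^*\om$ is bounded by $C/\rho$ and supported in the annuli, whose total volume is at most $C\rho^2$. By H\"older's inequality and \eqref{poinc}, every $\ad E$-valued $a$ satisfies
\begin{equation}\label{dual}
\Big|\int\langle\om,d_{B_0}^+a\rangle\Big|\leq C\min\big\{\rho\|\nabla_{B_0}a\|_2,\ \rho^{1/2}\|a\|_4\big\}.
\end{equation}

By \eqref{boch} with $u=1$, the elliptic operator $d_{B_0}^+d_{B_0}^*$ is invertible. Hence there is a smooth $a_0$ with $d_{B_0}^+a_0=\om$. Put $A_t=B_0+ta_0$, so that
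$$e(A_t)=2t^2\|\om\|_2^2+O(t^3).$$
Here and below $t\downarrow0$ with $k$ fixed, and the implied constants may depend on $k$.

Let $B$ be an instanton and put $b=A_t-B$. If both inequalities in (i) hold with $c=1$, there is nothing to prove. Otherwise $\|b\|_4=O(t)$, and so $B-B_0=ta_0-b$ is also $O(t)$ in $L^4$. Since $B$ and $B_0$ are both anti-self-dual, $d_{B_0}^+b=t\om+O(t^2)$ in $L^2$. Moreover $\|\nabla_{B_0}b\|_2\leq\|b\|_B+O(t^2)$. Thus \eqref{dual} gives
$$t\|\om\|_2^2\leq C\min\big\{\rho\|b\|_B,\ \rho^{1/2}\|b\|_4\big\}+O(t^2).$$
As $\|\om\|_2\geq C^{-1}$ and $\rho^{-2}=1+k$, both inequalities follow for small $t$, with a universal $c$.
\end{proof}

\begin{proof}[Proof of \emph{(ii)}]
Fix a smooth instanton of charge $k+1$ and a point $x_0$. Splice in at $x_0$ a standard \emph{self-dual} connection of charge $-1$ and scale $\lambda_j\to0$, cutting off both in radial gauges at distance comparable to $\lambda_j^{1/2}$, as in \cite[\S7.2]{DK}. The curvature on the neck is bounded, so the energy there tends to zero. We obtain smooth connections $A_j$ of charge $k$ with $\|F_{A_j}^+\|_2^2\to8\pi^2$. The forms
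$$\tr(F_{A_j}\wedge F_{A_j})=\big(|F_{A_j}^-|^2-|F_{A_j}^+|^2\big)dx$$
converge weakly to a smooth density plus an atom of mass $-8\pi^2$ at $x_0$.

Suppose that along a subsequence there are instantons $B_j$ for which $b_j=A_j-B_j$ has $\|b_j\|_4\leq\Lambda$. Take $M$ disjoint annuli $\{r<|x-x_0|<2r\}$, all with $r$ small. Along a further subsequence, one of them, $U$, has $\|b_j\|_{L^4(U)}\leq\Lambda M^{-1/4}$. Let $\chi$ be a cut-off that passes from one to zero outwards across $U$, with $\|d\chi\|_4\leq C$. For large $j$,
$$\int\chi\tr(F_{A_j}\wedge F_{A_j})\leq-4\pi^2,\qquad\text{whereas}\qquad\int\chi\tr(F_{B_j}\wedge F_{B_j})\geq0 .$$
The two Chern--Weil forms differ by
$$d\tr\big(b_j\wedge(F_{A_j}+F_{B_j})-\tfrac13b_j\wedge b_j\wedge b_j\big),$$
an identity that holds weakly for $W^{1,2}$ connections by approximation. Hence
$$4\pi^2\leq C\Lambda M^{-1/4}\big(\|F_{A_j}\|_2+\|F_{B_j}\|_2+\Lambda^2\big).$$
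The curvatures are bounded in $L^2$ independently of $M$, so this is false for large $M$.
\end{proof}

\begin{rmk}
The argument also controls almost critical points. Since $d_A^*F_A=2d_A^*F_A^+$, Lemma \ref{key} with $w=0$ and $\nu=0$ can be combined with \eqref{H1} to give
$$\|A-B\|_B\leq C_D(1+k)\sup_{\|a\|_A\leq1}\int\langle F_A,d_Aa\rangle$$
whenever $e(A)<D<16\pi^2$, however the curvature of $A$ is concentrated.
\end{rmk}

\end{document}
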